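\documentclass[10pt,oneside]{amsart}
\usepackage{geometry,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\pdim}{\dim_{\mathrm P}}
\newcommand{\adim}{\dim_{\mathrm A}}

\begin{document}

\title{Fractal distributions under all smooth maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a typical measure of an ergodic fractal distribution on $\R^d$ has
exact dimensional images under all linear maps simultaneously, answering a
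question of Hochman. More generally, we find the local dimension of its image
under every $C^\infty$ map. These dimensions are given by a minimum over a
countable family of subspaces, which extends Wu's planar theorem on exceptional
directions to all dimensions. The applications include a formula for all
projections of an arbitrary self-similar measure and the sharp bound on
exceptional projections for Assouad dimension. We also show that conditional
measures need not be exact dimensional in all directions simultaneously.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fractal distributions were introduced by Hochman \cite{H} to describe what one
sees upon magnifying a measure around a typical point. They are a
coordinate-free form of Furstenberg's CP-processes \cite{Fu}. If a linear map is
fixed in advance, a typical measure of an ergodic fractal distribution has an
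exact dimensional image, whose dimension is not random. If the map may depend on
the measure, the projection theorems of Hochman and Shmerkin \cite{HS} and of
\cite{H} give only a lower bound.

We prove that this bound is an equality, for all linear maps and indeed for all
smooth maps at once. The reason is that the dimensions of all projections are
determined by those of countably many. In the plane this countability was
discovered by Wu \cite{Wu}. His paper is the closest earlier work, and we use his
strategy.

The results are stated below, each with a reference to its proof.

\subsection{Standing notation}

For a linear subspace $K\le\R^d$, let $\pi_K$ be the orthogonal projection with
\emph{kernel} $K$. Thus $\dim\pi_KW=\dim(W+K)-\dim K$. The subspaces of $\R^d$
form a compact space under the metric $\|\pi_K-\pi_{K'}\|$, in which those of a
given dimension form an open and closed set.

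We write $f\theta$ for the push-forward of a measure $\theta$ by $f$. The lower
and upper limits of $\log\theta(B_r(x))/\log r$ as $r\to0$ are
$\underline D_\theta(x)$ and $\overline D_\theta(x)$, and $D_\theta(x)$ is their
common value when they agree. If $D_\theta$ exists and is constant $\theta$-a.e.,
then $\theta$ is \emph{exact dimensional} and the constant is $\dim\theta$.
Packing and Assouad dimension are denoted $\pdim$ and $\adim$. Logarithms are in
base $2$.

A \emph{fractal distribution} (FD) is a probability distribution on Radon measures
on $\R^d$, normalized to give $[-1,1]^d$ unit mass, which is invariant under
scaling about the origin and whose null sets are unchanged when the origin is
moved to a typical point of the measure \cite[Definition 1.2]{H}. It is an EFD if
it is ergodic under scaling. Its measures may be infinite, so statements about
their images refer to restrictions to bounded sets of positive measure.

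\subsection{Projections of measures}

Let $P$ be an EFD. For each linear map $\pi:\R^d\to\R^k$ there is a number
$E_P(\pi)$ such that, for $P$-a.e.\ $\mu$, the image $\pi\mu$ is exact dimensional
of dimension $E_P(\pi)$ \cite[Theorem 1.22]{H}. It depends only on $\ker\pi$, and
we write
\[
e(K)=E_P(\pi_K),\qquad \dim P=e(\{0\}).
\]
By \cite[Theorem 1.10]{HS} and \cite[Theorems 1.21 and 1.23]{H}, for $P$-a.e.\
$\mu$ and every regular $C^1$ map $f$, the lower Hausdorff dimension of $f\mu$ is
at least $\essinf_{x\sim\mu}E_P(Df(x))$. Problem 1.26 of \cite{H} asks whether,
almost surely, $\pi\mu$ is exact dimensional of dimension $E_P(\pi)$ for
\emph{every} linear $\pi$. Our main result contains a positive answer.

\begin{thm}\label{thm:main}
Let $P$ be an EFD on $\R^d$. Then $P$-a.e.\ $\mu$ has the following property. For
every $k$, every $C^\infty$ map $f:\R^d\to\R^k$ and every bounded Borel set $B$,
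\[
D_{f(\mu|_B)}(f(x))=E_P(Df(x))\qquad\text{for $\mu$-a.e.\ }x\in B.
\]
In particular, for every linear $\pi$ the image $\pi\mu$ is exact dimensional and
$\dim\pi\mu=E_P(\pi)$.
\end{thm}

Nothing is assumed about the rank of $Df$. Exact dimensionality of all linear
images follows also for non-ergodic FDs. On the other hand, $C^\infty$ cannot be
replaced by $C^q$ for any finite $q$ (Section \ref{sub:Cq}). Nor can typical
measures be replaced by arbitrary measures generating $P$
\cite[Proposition 1.24]{H}.

The theorem rests on a description of the function $e$. A point $\pi_Kx$ is
determined by $\pi_Wx$ and by $\dim\pi_KW$ further coordinates, so
\begin{equation}\label{eq:trivial}
e(K)\le e(W)+\dim\pi_KW\qquad\text{for all subspaces }K,W
\end{equation}
(see Section \ref{sub:upper}).

\begin{defn}
A subspace $W$ is \emph{essential} if $e(W)<e(U)+\dim\pi_WU$ for every subspace
$U\ne W$. The family of essential subspaces is denoted $\cW$.
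\end{defn}

\begin{thm}\label{thm:structure}
For every EFD on $\R^d$ the family $\cW$ is at most countable, and for every
subspace $K$,
\begin{equation}\label{eq:min}
e(K)=\min_{W\in\cW}\big(e(W)+\dim\pi_KW\big).
\end{equation}
\end{thm}

Both theorems are proved in Section \ref{sec:essential}. If $K$ has codimension
$k$, the choices $W=\{0\}$ and $W=\R^d$ in \eqref{eq:trivial} give the two terms
of Marstrand's value $\min\{\dim P,k\}$. Theorem \ref{thm:structure} says that
countably many more terms of the same kind account for every dimension drop. It
can happen that infinitely many are needed (Section \ref{sub:Cq}).

For $d=2$, Theorem \ref{thm:structure} is equivalent to Wu's theorem that
$e(K)=\min\{1,\dim P\}$ for all but countably many lines $K$ \cite{Wu}. Combined
with \cite{H}, that theorem already yields the planar linear case of Theorem
\ref{thm:main}. Wu's method has also been taken to higher dimensions by Li, Pan
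and Zhang \cite{LPZ}, for a different problem: projections of self-affine measures
in Furstenberg-typical directions.

\subsection{Exceptional projections}

For a set $F\subseteq\R^2$, Orponen \cite{Or} showed that the lines $K$ with
$\adim\pi_KF<\min\{1,\adim F\}$ form a set of Hausdorff dimension zero, and Wu
\cite{Wu} showed that this set is countable. Formula \eqref{eq:min} gives the
optimal statement in every dimension and at every threshold.

\begin{thm}\label{thm:exceptional}
Let $1\le k<d$, $0<\alpha\le d$ and $0<u\le\min\{k,\alpha\}$. In the Grassmannian
of subspaces of codimension $k$, consider either of the sets
\begin{enumerate}
\item $\{K:e(K)<u\}$, for an EFD of dimension $\alpha$;
\item $\{K:\adim\pi_KF<u\}$, for any $F\subseteq\R^d$ with $\adim F=\alpha$.
\end{enumerate}
If $u\le\alpha-(d-k)$ the set is empty. Otherwise it is contained in a countable
union of varieties of the form $\{K:\dim\pi_KW\le r\}$, each of dimension at most
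\begin{equation}\label{eq:exceptional}
k(d-k)-\big(\lfloor\alpha-u\rfloor+1\big)\big(k-\lceil u\rceil+1\big).
\end{equation}
For all such parameters there is a compact $F$ for which the set in (2) has
exactly this dimension.
\end{thm}

See Section \ref{sub:exceptional}. For $u=\min\{k,\alpha\}$, Fraser
\cite[Question 17.8.1]{Fr} asked about the bound $k(d-1-k)$ in (2). Selmi
\cite{Se} observed that flat sets violate it when $k\ge2$, and left open both the
case $k=1$ and the optimal bound. The theorem settles both; in particular Fraser's
bound is correct for $k=1$.

\subsection{Conditional measures on subspaces}

Let $\mu_{[x]_\pi}$ denote the conditional measure of $\mu$ on the fiber
$\pi^{-1}(\pi x)$. For each fixed $\pi$ and $P$-a.e.\ $\mu$,
\begin{equation}\label{eq:conservation}
\mu_{[x]_\pi}\text{ is exact dimensional, of dimension }\dim P-E_P(\pi),
\text{ for $\mu$-a.e.\ }x.
\end{equation}
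This is Furstenberg's dimension conservation, in the form of
\cite[Theorem 1.30]{H}. The first problem in \cite[Section 1.9]{H} asks whether
three properties hold for all $\pi$ at once: exact dimensionality of projections,
exact dimensionality of conditional measures, and dimension conservation. Theorem
\ref{thm:main} deals with the first. For the other two we have the following.

\begin{thm}\label{thm:fibers}
Let $P$ be an EFD. For $P$-a.e.\ $\mu$, the following hold for every linear map
$\pi$, where $K=\ker\pi$.
\begin{enumerate}
\item $\overline D_{\mu_{[x]_\pi}}(x)\le\dim P-E_P(\pi)$ for $\mu$-a.e.\ $x$.
\item If $e(K)<e(V)+\dim V-\dim K$ for all $V\supsetneq K$, and in particular if
$E_P(\pi)<1$, then \eqref{eq:conservation} holds.
\end{enumerate}
Consequently, if $\dim P\le1$ then \eqref{eq:conservation} holds for every $\pi$.
\end{thm}

See Section \ref{sub:fibers}. Above dimension $1$, Rapaport \cite{Ra} found a
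self-similar measure for which dimension conservation fails in some directions.
Its conditional measures in those directions are discrete, and so are exact
dimensional. We show that exact dimensionality can fail too, as soon as the
dimension exceeds $1$.

\begin{prop}\label{prop:counter}
For each $1<\alpha<2$ there is an EFD $P$ on $\R^2$ of dimension $\alpha$ such
that $P$-a.e.\ $\mu$ admits a linear map $\pi:\R^2\to\R$ with
\[
\underline D_{\mu_{[x]_\pi}}(x)=0\quad\text{and}\quad
\overline D_{\mu_{[x]_\pi}}(x)=\alpha-1\qquad\text{for $\mu$-a.e.\ }x.
\]
\end{prop}

The construction is in Section \ref{sub:counter}.

\subsection{FDs with additional invariance}

A connected group acts trivially on any countable family of subspaces that it
preserves. This gives the next corollary, which strengthens
\cite[Proposition 1.38]{H}, where an orbit with non-empty interior is required.

\begin{cor}\label{cor:group}
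Let $P$ be an EFD whose measure class is preserved by a group $A\le GL_d(\R)$, and
let $A^\circ$ be the identity component of the closure of $A$. Then every
essential subspace is $A^\circ$-invariant. If $A^\circ$ acts irreducibly on
$\R^d$, then $E_P(\pi)=\min\{\rank\pi,\dim P\}$ for all $\pi$.
\end{cor}

The proofs apply also to self-similar measures, that is, to probability measures
$\nu=\sum p_i\,\varphi_i\nu$, where the sum is finite, $p_i>0$, and
$\varphi_i(x)=r_iU_ix+v_i$ with $0<r_i<1$ and $U_i$ orthogonal. No separation
condition is needed.

\begin{thm}\label{thm:selfsimilar}
Let $\nu$ be a self-similar measure on $\R^d$, let $G$ be the closed group
generated by the $U_i$, and let $G^\circ$ be its identity component. Every linear
image $\pi\nu$ is exact dimensional, and $\dim\pi g\nu=\dim\pi\nu$ for all
$g\in G$. For every $C^\infty$ map $f:\R^d\to\R^k$,
\[
D_{f\nu}(f(x))=\min_W\big(\dim\pi_W\nu+\dim Df(x)W\big)
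\qquad\text{for $\nu$-a.e.\ }x,
\]
where $W$ ranges over the $G^\circ$-invariant subspaces. In particular, if $\pi$
has rank $k$ and $\dim\pi W=\min\{k,\dim W\}$ for all such $W$, then
$\dim\pi\nu=\min\{k,\dim\nu\}$. This holds for every $\pi$ when $G^\circ$ is
irreducible.
\end{thm}

See Section \ref{sub:groups}. The conclusion $\dim\pi\nu=\min\{k,\dim\nu\}$ was
obtained in \cite{HS,FJ} when $G$ is transitive on $k$-planes, and by Algom and
Shmerkin \cite{AS} when the orbit of $\pi$ contains the osculating planes of a
non-degenerate curve. They ask in \cite[Section 4.1]{AS} whether $\dim\pi g\nu$ is
independent of $g$, and the theorem shows that it is.

\subsection{Open problems}

\begin{enumerate}
\item Which functions $e$ arise from EFDs on $\R^d$?
\item How does the gap in Proposition \ref{prop:gap} depend on the margin $\eta$
in its proof? Our argument gives no explicit rate.
\end{enumerate}

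\section{Preliminaries}

\subsection{Dimension and entropy}\label{sub:entropy}

For $t\ge0$ let $\cD_t$ be the partition of Euclidean space into dyadic cubes of
side $2^{-\lfloor t\rfloor}$, and let $H_t(\theta)$ be the Shannon entropy of a
probability measure $\theta$ with respect to $\cD_t$. For a random vector $X$ we
write $X_t$ for the cell $\cD_t(X)$ that contains it. We use freely the concavity
of entropy, the chain rules for entropy and for mutual information $I$, and
Pinsker's inequality \cite{CT}. If one random variable takes $O(1)$ values given
another, its conditional entropy is $O(1)$. Thus $H_t$ changes by $O(1)$ under
isometries, under linear maps with bounded bi-Lipschitz constant, and under
perturbations of size $O(2^{-t})$.

We also need some standard facts about a finite measure $\theta$; see \cite{Fa} and
\cite[Section 6.1]{H}. Its local dimensions can be computed a.e.\ with dyadic cubes
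in place of balls. If $\theta'\ll\theta$, the two have the same local dimensions
$\theta'$-a.e. If $\overline D_\theta\le a$ a.e., then $\theta$ is carried by a
Borel set of packing dimension at most $a$. Conversely,
$\overline D_\theta\le\pdim E$ at $\theta$-a.e.\ point of any set $E$.

Finally, for a compactly supported probability measure on $\R^d$,
\begin{equation}\label{eq:fatou}
\int\underline D_\theta\,d\theta\le\liminf_n\frac{H_n(\theta)}n
\le\limsup_n\frac{H_n(\theta)}n\le\int\overline D_\theta\,d\theta.
\end{equation}
This is Fatou's lemma. The required domination holds because the cells of $\cD_n$
of mass less than $2^{-an}$ have total mass $O(2^{(d-a)n})$.

\subsection{The inverse theorem for entropy}

Let $\theta$ be a probability measure on $[0,1)^k$. A \emph{level-$i$ component}
of $\theta$ is the random measure obtained by choosing $x\sim\theta$, conditioning
$\theta$ on $\cD_i(x)$, and rescaling this cube to $[0,1)^k$. For $V\le\R^k$, we
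call $\theta$ \emph{$(V,\varepsilon,l)$-saturated} if
\[
\tfrac1lH_l(\theta)\ge\tfrac1lH_l(\pi_V\theta)+\dim V-\varepsilon.
\]

\begin{thm}[Hochman {\cite[Theorem 2.8]{H2}}]\label{thm:inverse}
For every $\varepsilon>0$ and all large $l$ there is a $\delta>0$ such that the
following holds for all large $m$. If $\sigma,\tau$ are probability measures on
$[0,1)^k$ and $H_m(\sigma*\tau)<H_m(\sigma)+\delta m$, then there are subspaces
$V_0,\dots,V_m\le\R^k$ with this property. For $i$ uniform in $\{0,\dots,m\}$,
with probability greater than $1-\varepsilon$, a level-$i$ component of $\sigma$
is $(V_i,\varepsilon,l)$-saturated and a level-$i$ component of $\tau$ gives mass
at least $1-\varepsilon$ to the $\varepsilon$-neighborhood of a translate of
$V_i$.
\end{thm}

Let $p_{\varepsilon,l,m}(\sigma)$ be the probability that a level-$i$ component of
$\sigma$, with $i$ uniform in $\{0,\dots,m-1\}$, is $(V,\varepsilon,l)$-saturated
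for some $V\ne\{0\}$.

\begin{cor}\label{cor:inverse}
For every $\varepsilon>0$ and all large $l$ there is a $\delta>0$ such that, for
all large $m$,
\[
H_m(\sigma*\tau)<H_m(\sigma)+\delta m\quad\Longrightarrow\quad
\tfrac1mH_m(\tau)\le k\,p_{\varepsilon,l,m}(\sigma)+\varepsilon.
\]
\end{cor}

\begin{proof}
Write $p=p_{\varepsilon,l,m}(\sigma)$. Take an integer $r$, large in terms of
$\varepsilon$ and $k$, and apply the theorem with $2^{-r}$ in place of
$\varepsilon$. The proportion of indices $i<m$ with $V_i\neq\{0\}$ is at most
$p+O(2^{-r}+1/m)$. Hence, outside an event of probability $p+O(2^{-r}+1/m)$, a
component $\tau'$ of $\tau$ at a random level $i<m$ has all but $2^{-r}$ of its
mass within $2^{-r}$ of a point. In that case $H_r(\tau')=O(1)$, and in any case
$H_r(\tau')\le kr$. Since
\[
m\,\E H_r(\tau')=\sum_{i<m}\big(H_{i+r}(\tau)-H_i(\tau)\big)\ge rH_m(\tau)-kr^2,
\]
we obtain $H_m(\tau)/m\le kp+O(1/r+r/m)$, with constants depending only on $k$.
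\end{proof}

\subsection{Cascades}\label{sub:cascades}

The next definition lets us treat EFDs and self-similar measures together.

\begin{defn}
A \emph{cascade} is a random experiment in two stages. The first stage produces a
probability measure $\mu$ on $[-1,1]^d$, whose distribution we denote $Q$, and
possibly other data. Given the first stage, the second produces a point $Z$ with
law $\mu$. Its sample space carries an increasing family $(\cF_t)_{t\ge0}$ of
finite partitions, with $\cF_0$ trivial, and random probability measures $\mu_t$
on $[-1,1]^d$, constant on the atoms of $\cF_t$, with $\mu_0=\mu$. All these
objects are jointly measurable, and:
\begin{enumerate}
\item[(C1)] On each atom of $\cF_t$, the conditional law of $Z$ is the image of
$\mu_t$ under a homothety with ratio in $[c2^{-t},2^{-t}]$, where $c>0$ is a
constant.
\item[(C2)] Over both stages, each $\mu_t$ has distribution $Q$. For each bounded
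Borel function $\phi$, a.s.\ $\frac1T\int_0^T\phi(\mu_t)\,dt\to\int\phi\,dQ$.
\item[(C3)] For each subspace $K$ there is a number $e(K)$ such that a.s.\
$\pi_K\mu$ is exact dimensional of dimension $e(K)$.
\end{enumerate}
\end{defn}

Essential subspaces of a cascade are defined from $e$ as before.

An ergodic dyadic CP-distribution is a distribution on pairs $(\mu,Z)$, where $Z$
has law $\mu$ given $\mu$, which is invariant and ergodic under magnification of
the dyadic subcube containing $Z$. It defines a cascade. Let $\cF_t$ be the
partition according to $Z_{\lceil t\rceil}$, and let $\mu_t$ be the corresponding
component of $\mu$. Then (C1) is clear, (C2) follows from invariance and the
ergodic theorem, and (C3) is \cite[Theorem 1.22]{H}. The dimension in (C3) is
constant by ergodicity, since passing to a component does not change it.

Every EFD $P$ is the centering of an ergodic dyadic CP-distribution, and the
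centering of an ergodic CP-distribution in any base is an EFD
\cite[Theorems 1.14 and 1.15, Sections 3.2 and 5.5]{H}. The construction given
there has the following property.
\begin{itemize}
\item[($*$)] A $P$-distributed measure is the increasing limit of its restrictions
to random cubes $E_0\subseteq E_1\subseteq\cdots$. Each restriction is, up to a
homothety and a scalar factor, a $Q$-distributed measure.
\end{itemize}
In particular $P$ and the cascade have the same function $e$.

\section{Bounds for the dimension of images}

We fix a cascade for this section and the next, and write
$h_n(K)=\int H_n(\pi_K\mu)\,dQ(\mu)$. By (C3) and \eqref{eq:fatou},
$h_n(K)/n\to e(K)$. The first two subsections are versions of the method of local
entropy averages of \cite{HS}. We give proofs because we need uniform and
pointwise statements.

\subsection{Entropy of projections}

\begin{lem}\label{lem:uniform}
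\begin{enumerate}
\item There is a constant $C$ with $h_n(K)\le ne(K)+C$ for all $n$ and $K$.
\item The function $e$ is lower semi-continuous.
\item If $e>a$ on a compact set $\mathcal K$ of subspaces, then a.s.\
$\liminf_n\inf_{K\in\mathcal K}H_n(\pi_K\mu)/n\ge a$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\E_0$ denote expectation over the second stage. On an atom of $\cF_t$ the
variable $(\pi_KZ)_t$ takes $O(1)$ values. Conditioning on $\cF_t$ therefore
gives, for all $K$, $t\ge0$ and $l\in\mathbb N$,
\begin{equation}\label{eq:step}
H_{t+l}(\pi_K\mu)-H_t(\pi_K\mu)\ge\E_0H_l(\pi_K\mu_t)-C.
\end{equation}
Averaging over the first stage shows that $h_n(K)-C$ is superadditive, which
proves (1).

Enlarge $C$ so that $|H_l(\pi_K\theta)-H_l(\pi_{K'}\theta)|\le C$ for all $\theta$
on $[-1,1]^d$ whenever $K$ is within $2^{-l}$ of $K'$. For such $K$, part (1)
gives $e(K)\ge(h_l(K')-2C)/l$. This proves (2).

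For (3), given $K'\in\mathcal K$ choose $l$ with $h_l(K')-2C>al$. Integrating
\eqref{eq:step} over $0\le t\le n-l$, we find for all $K$ within $2^{-l}$ of $K'$
that
\[
lH_n(\pi_K\mu)\ge\E_0\int_0^{n-l}\big(H_l(\pi_{K'}\mu_t)-2C\big)\,dt.
\]
The right side does not involve $K$. By (C2) and bounded convergence it is a.s.\
$n(h_l(K')-2C)+o(n)$. Finitely many such neighborhoods cover $\mathcal K$.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{prop:lower}
For $Q$-a.e.\ $\mu$, every $C^1$ map $f:\R^d\to\R^k$ satisfies
$\underline D_{f\mu}(f(x))\ge e(\ker Df(x))$ at $\mu$-a.e.\ $x$.
\end{prop}

\begin{proof}
Fix an outcome of the first stage for which the limit in (C2) holds a.s.\ for the
countably many functions $\theta\mapsto H_l(\pi\theta)$, where $l\in\mathbb N$ and
$\pi$ is a rational matrix. Then fix $f$. Probabilities below refer to the second
stage, and constants may depend on $f$ but not on $l$.

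Fix $l$ and $s\in[0,l)$, and put $t_j=s+jl$. For each atom of $\cF_{t_j}$ select a
point in the support of the conditional law of $Z$, and let $\xi_j\in\cD_{t_j}$ be
the cell containing its $f$-image. Thus $\xi_j$ is $\cF_{t_j}$-measurable and lies
within $O(2^{-t_j})$ of $f(Z)$. For $j\ge1$, let $q_j$ be the conditional
probability, given $\cF_{t_{j-1}}$, of the value actually taken by $\xi_j$.

By successive conditioning, the integral of $(q_1\cdots q_N)^{-1}$ over the event
that $(\xi_1,\dots,\xi_N)$ equals a given sequence is at most $1$. Each value of
$\cD_{t_N}(f(Z))$ is compatible with at most $C^N$ sequences. Therefore
\[
\E_0\,\frac{f\mu(\cD_{t_N}(f(Z)))}{q_1\cdots q_N}\le C^N.
\]
By Borel--Cantelli, a.s.\ $f\mu(\cD_{t_N}(f(Z)))\le(2C)^Nq_1\cdots q_N$ for all
large $N$.

Given $\cF_{t_{j-1}}$, the variable $\xi_j$ takes $O(2^{lk})$ values. So
$-\log q_j$ has second moment bounded in $j$, and its conditional mean is the
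entropy of $\xi_j$ on the current atom. Let $\pi$ be a rational matrix within
$2^{-l}$ of $Df(Z)$. For large $j$, on that atom $f$ is within $O(2^{-t_j})$ of an
affine map with linear part $\pi$. Hence the conditional mean is
$H_l(\pi\mu_{t_{j-1}})+O(1)$. The law of large numbers for martingale differences
now gives, almost surely,
\[
\liminf_{n\to\infty}\frac1n\Big(-\log f\mu(\cD_n(f(Z)))
-\sum_{j:\,t_j\le n}\big(H_l(\pi\mu_{t_j})-C'\big)\Big)\ge0.
\]
By Fubini's theorem, a.s.\ this holds for Lebesgue-a.e.\ $s$. Average over $s$,
using Fatou's lemma, and apply (C2). We get, almost surely,
\[
\underline D_{f\mu}(f(Z))\ge\frac1l\int H_l(Df(Z)\theta)\,dQ(\theta)-O(1/l).
\]
As $l\to\infty$ the right side tends to $e(\ker Df(Z))$.
\end{proof}

\subsection{The upper bound}\label{sub:upper}

The upper bound involves no dynamics. It comes from a version with parameters of
the Sard--Federer theorem \cite[3.4.3]{Fe}, which we prove by the classical
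stratification, as in \cite[\S3]{Mi}.

\begin{lem}\label{lem:sard}
Let $\Omega\subseteq\R^a\times\R^w$ be open, $f:\Omega\to\R^k$ a $C^\infty$ map,
$A\subseteq\R^a$ non-empty and $r\ge0$ an integer. Let
\[
\Sigma=\{(x,y)\in\Omega:x\in A,\ \rank\partial_yf(x,y)=r\}.
\]
Then $\pdim f(\Sigma)\le\pdim A+r$.
\end{lem}

\begin{proof}
Packing dimension is countably stable, so we may work locally. Suppose first that
$r=0$. We use induction on $w$. The case $w=0$ holds because $f$ is locally
Lipschitz.

Let $\Sigma'\subseteq\Sigma$ be the set where all $y$-derivatives of $f$ of
positive order vanish. At a point of $\Sigma\setminus\Sigma'$, some
$y$-derivative $\psi$ of a coordinate of $f$ has $\psi=0$ and
$\partial_y\psi\ne0$. Thus $\Sigma\setminus\Sigma'$ is covered by countably many
smooth graphs, on each of which one $y$-coordinate is a function of $x$ and of the
remaining $y$-coordinates $y'$. By the chain rule, the restriction of $f$ to such
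a graph has zero $y'$-derivative at points of $\Sigma$. So the induction
hypothesis applies to it.

To treat $\Sigma'$, fix $s>\pdim A$. We may restrict to a compact box in $\Omega$
and assume that $A$ has upper box dimension less than $s$. For every $q$, Taylor's
theorem gives
\[
|f(x,y)-f(\tilde x,\tilde y)|=O_q\big(|x-\tilde x|+|y-\tilde y|^q\big)
\qquad\text{when }(x,y)\in\Sigma'.
\]
Hence $f(\Sigma')$ is covered by $O(\varepsilon^{-s-w/q})$ sets of diameter
$O_q(\varepsilon)$. Since $q$ and $s$ are arbitrary, the case $r=0$ follows.

For general $r$, near a point of $\Sigma$ we can permute the coordinates of $f$
and of $y$ so that $x$, $u=(f_1,\dots,f_r)$ and $v=(y_{r+1},\dots,y_w)$ form a
smooth coordinate system. In it the rank condition reads $\partial_vf=0$. Now
apply the case $r=0$ with the parameter $(x,u)$ ranging over $A\times\R^r$, a set
of packing dimension at most $\pdim A+r$.
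\end{proof}

\begin{prop}\label{prop:upper}
Let $\theta$ be a finite measure on $\R^d$ such that $\pi_W\theta$ is exact
dimensional, and let $f:\R^d\to\R^k$ be $C^\infty$. Then
\[
\overline D_{f\theta}(f(x))\le\dim\pi_W\theta+\dim Df(x)W
\qquad\text{for $\theta$-a.e.\ }x.
\]
\end{prop}

\begin{proof}
Choose $A\subseteq W^\perp$ carrying $\pi_W\theta$ with
$\pdim A\le\dim\pi_W\theta$. The sets
$\Sigma_r=\{x:\pi_Wx\in A,\ \dim Df(x)W=r\}$ together have full measure. By the
lemma, $\overline D_{f\theta}\le\pdim A+r$ at $f\theta$-a.e.\ point of
$f(\Sigma_r)$.
\end{proof}

Taking $f=\pi_K$ and a $Q$-typical $\theta$ proves \eqref{eq:trivial} for every
cascade.

\section{Essential subspaces}\label{sec:essential}

The main step is the following.

\begin{prop}\label{prop:gap}
Let $W$ be an essential subspace of a cascade, with $W\ne\{0\},\R^d$. Then
\[
\liminf_{K\to W,\ K\ne W}e(K)>e(W).
\]
\end{prop}

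\subsection{Outline of the argument}

Suppose that $K$ is at distance about $2^{-n}$ from $W$. Then $\pi_KZ$ is
essentially $X+Y$, where $X=\pi_WZ$, and $Y$ has size $2^{-n}$ and records a
position along the fiber. Between the scales $2^{-n}$ and $2^{-2n}$, the sum
resembles a convolution. If it has more entropy than $X$ there, Lemma
\ref{lem:uniform}(1) turns this gain on a single range of scales into a gain in
$e(K)$. This is the strategy of \cite{Wu}.

In higher dimensions, growth under convolution can be blocked by saturation along a
proper subspace, which may vary with the scale and with the measure. We exclude
all such subspaces together, using Lemma \ref{lem:uniform}(3) and a convex
functional. Each half of the definition of an essential subspace is used.
Comparison with subspaces of $W$ shows that $Y$ has positive entropy, and
comparison with subspaces containing $W$ shows that $X$ is not saturated. The
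dependence between $X$ and $Y$ is handled by a bound on their mutual information.

\subsection{Proof of Proposition \ref{prop:gap}}

Write $b=e(W)$ and identify $W^\perp$ with $\R^k$. Since $W$ is essential and $e$
is lower semi-continuous, compactness provides $0<\eta<1$ such that
\begin{align}
e(U)&>b+\eta&&\text{for every hyperplane $U$ of $W$},\label{eq:below}\\
e(W\oplus V)&>b-\dim V+\eta&&\text{for every }\{0\}\ne V\le\R^k.\label{eq:above}
\end{align}

A subspace $K\ne W$ close to $W$ has the form $\{y-Ty:y\in W\}$ for a small
non-zero linear map $T:W\to\R^k$. Define $n$ by $2^{-n-1}<\|T\|\le2^{-n}$, so that
$n\to\infty$ as $K\to W$. Let $z,z'$ be uniform in $[0,1)^k$, independent of each
other and of the cascade, and put
\[
X=\pi_WZ+z,\qquad Y=T(Z-\pi_WZ)+z'.
\]
Conditional laws are always taken with $z,z'$ and the first stage held fixed.
Entropies and mutual informations of random variables are computed in the same way
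and then averaged over these data. All error terms are uniform in $K$. The
constants in $O(\cdot)$ depend only on the cascade, and not on the integers $l,m$
introduced below. The notation $o(\cdot)$ refers to $n\to\infty$ with $l,m$ fixed.

The linear part of $Z\mapsto X+Y$ has kernel $K$, and its singular values on
$K^\perp$ lie in $[1,\sqrt2]$. By Lemma \ref{lem:uniform}(1),
\begin{equation}\label{eq:budget}
H((X+Y)_{2n})\le2n\,e(K)+O(1).
\end{equation}
Also $H(X_s)=h_s(W)+O(1)=sb+o(n)$ for $n\le s\le3n$.

\medskip\noindent
\emph{Step 1: $Y$ has positive entropy and is almost independent of $X$.}
On an atom of $\cF_n$ the pair $(X_n,Y_{2n})$ takes $O(1)$ values. Hence
\[
H(X_{2n}\mid X_n,Y_{2n})\ge H(X_{2n}\mid\cF_n)-O(1)=h_n(W)-O(1).
\]
Since $H(X_{2n}\mid X_n,Y_n)\le H(X_{2n}\mid X_n)=nb+o(n)$, it follows that
\begin{equation}\label{eq:info}
I(X_{2n};Y_{2n}\mid X_n,Y_n)=o(n).
\end{equation}
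Next choose a unit vector $v\in\R^k$ with $|T^*v|=\|T\|$, and let
$U=W\cap(T^*v)^\perp$. The pair $(X_n,Y_{2n})$ determines $\pi_UZ$ to within
$O(2^{-n})$, while $Y_n$ takes only $O(1)$ values. So
\begin{equation}\label{eq:Yentropy}
H(Y_{2n}\mid X_n,Y_n)\ge h_n(U)-h_n(W)-O(1)\ge\eta n-o(n).
\end{equation}
The last inequality is uniform in $U$, by \eqref{eq:below}, Lemma
\ref{lem:uniform}(3) and Fatou's lemma.

\medskip\noindent
\emph{Step 2: reduction to convolutions.}
Fix $m$, let $N=\lfloor n/m\rfloor$, and choose $t$ uniformly from
$\{n,n+m,\dots,n+(N-1)m\}$, independently of everything else. Let $\sigma$ and
$\tau$ be the conditional laws of $X$ and of $Y$ given $(X_t,Y_t)$, rescaled from
the cubes $X_t$ and $Y_t$ to $[0,1)^k$. From now on $\E$ includes the average over
$t$. Conditioning on $\cF_t$ as in Step 1 gives
\begin{equation}\label{eq:sigma}
\E H_m(\sigma)\ge h_m(W)-O(1).
\end{equation}
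Summing over the values of $t$,
\[
N\,\E H_m(\tau)=\sum_tH(Y_{t+m}\mid X_t,Y_t)
\ge\sum_tH(Y_{t+m}\mid X_{2n},Y_t)\ge H(Y_{2n}\mid X_{2n},Y_n)-km.
\]
By \eqref{eq:info} and \eqref{eq:Yentropy} the right side is at least
$\eta n-o(n)$. Thus
\begin{equation}\label{eq:tau}
\E H_m(\tau)\ge\eta m-o(1).
\end{equation}

Put $J_t=I(X_t;Y_t\mid X_n,Y_n)$. By the chain rule,
\[
I(X_{t+m};Y_{t+m}\mid X_t,Y_t)\le J_{t+m}-J_t.
\]
By \eqref{eq:info} the left side has average $o(1)$ over $t$. Pinsker's inequality
then shows that the joint law of $(X_{t+m},Y_{t+m})$ given $(X_t,Y_t)$ is, on
average, within $o(1)$ in total variation of the product of its marginals.

This joint law lives on $4^{km}$ pairs of cubes. Consider the entropy of the sum
of the lower corners of the two cubes. It is a uniformly continuous function of
the joint law, with a modulus depending only on $k$ and $m$. For the true law it
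is within $O(1)$ of the conditional entropy of $(X+Y)_{t+m}$, and for the product
law it is within $O(1)$ of $H_m(\sigma*\tau)$. As $(X+Y)_t$ takes $O(1)$ values
given $(X_t,Y_t)$, we conclude that
\[
\frac1N\sum_tH\big((X+Y)_{t+m}\mid(X+Y)_t\big)\ge\E H_m(\sigma*\tau)-O(1)-o(1).
\]
The sum telescopes, and $H((X+Y)_n)=H(X_n)+O(1)=nb+o(n)$. Together with
\eqref{eq:budget} this gives
\begin{equation}\label{eq:reduction}
2e(K)\ge b+\tfrac1m\E H_m(\sigma*\tau)-O(1/m)-o(1).
\end{equation}

\medskip\noindent
\emph{Step 3: components of $\sigma$ are rarely saturated.}
Let $a_{\{0\}}=b$, and let $a_V=b-\dim V+\eta$ for $V\ne\{0\}$. For a compactly
supported probability measure $\theta$ on $\R^k$ define
\[
\Delta_l(\theta)=\sup_{V\le\R^k}\big(a_V-\tfrac1lH_l(\pi_V\theta)\big)^+.
\]
This function is bounded, universally measurable and, because entropy is concave,
convex. Since $\pi_V\pi_W=\pi_{W\oplus V}$, it follows from (C3), \eqref{eq:above}
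and Lemma \ref{lem:uniform}(3) that $\int\Delta_l(\pi_W\mu)\,dQ(\mu)\to0$ as
$l\to\infty$.

Let $i$ be uniform in $\{0,\dots,m-1\}$ and put $s=t+i$, so that $s$ is uniform
among the integers in $[n,n+Nm)$. Let $\sigma'$ be the conditional law of $X$
given $(X_s,Y_t)$, rescaled from $X_s$ to $[0,1)^k$. This is a level-$i$ component
of $\sigma$. Dropping the conditioning on $Y_t$ and telescoping,
\begin{equation}\label{eq:compupper}
\E H_l(\sigma')\le\frac1{Nm}\sum_s\big(H(X_{s+l})-H(X_s)\big)=lb+o(1).
\end{equation}

Now let $r=\lceil\sqrt l\rceil$, and define $\sigma''$ in the same way as
$\sigma'$ but with additional conditioning on $\cF_{s+r}$. By convexity,
$\E\Delta_l(\sigma')\le\E\Delta_l(\sigma'')$. On an atom of $\cF_{s+r}$ both $X$
and $Y$ vary by $O(2^{-s-r})$. Because $z,z'$ are uniform and $t\le s$, the pair
$(X_s,Y_t)$ is constant on the atom with probability $1-O(2^{-r})$. In that case
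$\sigma''$ is the image of $\pi_W\mu_{s+r}$ under a homothety with ratio in
$[c2^{-r},2^{-r}]$, and so
$\Delta_l(\sigma'')\le\Delta_l(\pi_W\mu_{s+r})+O(r/l)$. By (C2),
\begin{equation}\label{eq:complower}
\E\Delta_l(\sigma')\le\gamma_l:=\int\Delta_l(\pi_W\mu)\,dQ(\mu)+O(r/l+2^{-r}).
\end{equation}
Here $\gamma_l$ does not depend on $m$ or $K$, and $\gamma_l\to0$ as $l\to\infty$.

Consider the random variable
\[
\Gamma=\tfrac1lH_l(\sigma')-b+\Delta_l(\sigma').
\]
The term $V=\{0\}$ in $\Delta_l$ shows that $\Gamma\ge0$. By \eqref{eq:compupper}
and \eqref{eq:complower}, $\E\Gamma\le\gamma_l+o(1)$. If $\sigma'$ is
$(V,\varepsilon,l)$-saturated for some $V\ne\{0\}$, then
\[
\tfrac1lH_l(\sigma')\ge a_V-\Delta_l(\sigma')+\dim V-\varepsilon,
\]
that is, $\Gamma\ge\eta-\varepsilon$. For $\varepsilon<\eta$, Markov's inequality
therefore gives
\begin{equation}\label{eq:rare}
\E\,p_{\varepsilon,l,m}(\sigma)\le\frac{\gamma_l}{\eta-\varepsilon}+o(1).
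\end{equation}

\medskip\noindent
\emph{Step 4: entropy growth.}
Set $\varepsilon=\eta/4$. Fix $l$ so large that Corollary \ref{cor:inverse}
applies and $k\gamma_l/(\eta-\varepsilon)\le\eta/4$. Let $\delta$ be given by that
corollary, and let $m$ be large. Let $\rho$ be the probability that
$H_m(\sigma*\tau)\ge H_m(\sigma)+\delta m$. We always have $H_m(\tau)\le km$, so
the corollary, \eqref{eq:tau} and \eqref{eq:rare} imply
\[
\eta-o(1)\le\tfrac1m\E H_m(\tau)\le k\rho+\eta/2+o(1).
\]
Hence $\rho\ge\eta/(2k)-o(1)$. By concavity we always have
$H_m(\sigma*\tau)\ge H_m(\sigma)-O(1)$. With \eqref{eq:sigma} this yields
\[
\tfrac1m\E H_m(\sigma*\tau)\ge\tfrac1mh_m(W)+\frac{\delta\eta}{2k}-O(1/m)-o(1).
\]
Insert this in \eqref{eq:reduction}, let $K\to W$, and then let $m\to\infty$.
Since $\delta$ does not depend on $m$, we obtain
$\liminf e(K)\ge b+\delta\eta/(4k)$. \qed

\subsection{Proof of Theorems \ref{thm:structure} and \ref{thm:main}}
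\label{sub:mainproof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
We prove it for any cascade. Fix a countable base for the space of subspaces. By
Proposition \ref{prop:gap}, and because $\{0\}$ and $\R^d$ are isolated, each
$W\in\cW$ is the unique minimizer of $e$ on some member of the base. Hence $\cW$
is at most countable.

The rest is formal, and parallels the recovery of the rank function of a matroid
from its cyclic flats. Write $[U,K]=\dim\pi_KU=\dim(U+K)-\dim K$. This vanishes
exactly when $U\subseteq K$, and $[U,K]\le[U,W]+[W,K]$. Fix $K$ and consider the
subspaces $W$ with $e(K)=e(W)+[W,K]$; one of them is $K$. Choose one for which
$[W,K]$ is maximal and, subject to this, $\dim W$ is minimal. In view of
\eqref{eq:trivial}, it is enough to show that $W$ is essential.

Suppose that $e(W)\ge e(U)+[U,W]$. Then
\[
e(K)\ge e(U)+[U,W]+[W,K]\ge e(U)+[U,K]\ge e(K).
\]
So $U$ is one of the subspaces considered, and $[U,K]=[U,W]+[W,K]$. Maximality
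forces $[U,W]=0$, that is, $U\subseteq W$. Minimality then gives $U=W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider first a cascade. As $\cW$ is countable, for $Q$-a.e.\ $\mu$ the measure
$\pi_W\mu$ is exact dimensional of dimension $e(W)$ for all $W\in\cW$, and the
conclusion of Proposition \ref{prop:lower} holds. Fix such a $\mu$, and let $f$ be
any $C^\infty$ map. By Proposition \ref{prop:upper} and \eqref{eq:min}, at
$\mu$-a.e.\ $x$,
\[
\overline D_{f\mu}(f(x))\le\min_{W\in\cW}\big(e(W)+\dim Df(x)W\big)=e(\ker Df(x)).
\]
Combined with the lower bound, this gives
\begin{equation}\label{eq:cascademain}
D_{f\mu}(f(x))=e(\ker Df(x))\qquad\text{for $\mu$-a.e.\ }x.
\end{equation}
The validity of \eqref{eq:cascademain} for all $f$ is unaffected when $\mu$ is
multiplied by a scalar or moved by a homothety.

Now let $P$ be an EFD. By ($*$), for $P$-a.e.\ $\mu$ all the restrictions
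$\mu|_{E_n}$ have this property. The measure $f(\mu|_{B\cap E_n})$ is dominated by
both $f(\mu|_B)$ and $f(\mu|_{E_n})$. So these two have the same local dimensions
at $f(x)$ for $\mu$-a.e.\ $x\in B\cap E_n$. Letting $n\to\infty$ proves the
theorem.
\end{proof}

For a general FD, the ergodic components are EFDs \cite[Theorem 1.3]{H}. The set
of measures having a linear image that is not exact dimensional is a projection of
a Borel set, hence universally measurable. It is null for almost every component,
and therefore for the FD.

\section{Geometric consequences}

\subsection{Exceptional projections}\label{sub:exceptional}

\begin{proof}[Proof of Theorem \ref{thm:exceptional}]
Put $j=\lfloor\alpha-u\rfloor+1$ and $r=\lceil u\rceil-1$. Note that $j>d-k$
exactly when $u\le\alpha-(d-k)$. Recall that $\{K:\dim\pi_KW=\rho\}$, when
non-empty, is a submanifold of codimension $(\dim W-\rho)(k-\rho)$; see for
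instance \cite[Lemma 2.1]{Se}.

Take any cascade with $e(\{0\})=\alpha$. For $W\in\cW$ let $r_W$ be the largest
integer less than $u-e(W)$. By \eqref{eq:min},
\[
\{K:e(K)<u\}=\bigcup_{W\in\cW}\{K:\dim\pi_KW\le r_W\}.
\]
Clearly $r_W\le r$. By \eqref{eq:trivial} we have $\alpha\le e(W)+\dim W$, so
$\dim W-r_W>\alpha-u$, and hence $\dim W-r_W\ge j$. Every $K$ in the union thus
satisfies $\dim(K\cap W)\ge j$ for some $W$, which is impossible if $j>d-k$.
Otherwise each non-empty variety in the union has codimension at least $j(k-r)$.
This proves the claim about (1).

For (2) we use the same reduction as \cite[Section 5.2]{Wu}. By Furstenberg's
construction \cite[Section 5]{Fu}, there is an ergodic dyadic CP-distribution of
dimension $\adim F$, almost every measure of which is supported on a microset of
$F$. A microset is a Hausdorff limit $E$ of compact sets $E_i\subseteq[0,1]^d$,
each contained in a homothetic copy of $\overline F$. If $s>\adim\pi_KF$, each
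$\pi_KE_i$ is covered by $O(\varepsilon^{-s})$ balls of radius $\varepsilon$,
uniformly in $i$, and so is $\pi_KE$. Hence $\adim\pi_KF\ge e(K)$ for all $K$, and
the set in (2) is contained in $\{K:e(K)<u\}$.

For sharpness, suppose that $j\le d-k$ and take $W$ of dimension $w=j+r<d$. The
variety $\mathcal V=\{K:\dim\pi_KW\le r\}$ has dimension \eqref{eq:exceptional}.
If $\alpha\le w$, let $F\subseteq W$ be any compact set of Assouad dimension
$\alpha$. Then $\adim\pi_KF\le r<u$ for $K\in\mathcal V$. If $\alpha>w$, then
$\alpha-w<u-r\le1$. Let $F$ be the product of a cube in $W$ with an Ahlfors
regular Cantor set of dimension $\alpha-w$ in a line orthogonal to $W$. Then
$\adim F=\alpha$, and $\adim\pi_KF\le r+\alpha-w<u$ for $K\in\mathcal V$.
\end{proof}

\subsection{Conditional measures}\label{sub:fibers}

\begin{proof}[Proof of Theorem \ref{thm:fibers}]
Almost every $\mu$ satisfies the conclusion of Theorem \ref{thm:main}, and also
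satisfies \eqref{eq:conservation} for the countably many maps $\pi_W$, $W\in\cW$.
The assertions are local, so we replace $\mu$ by its normalized restriction to a
large cube.

(1) Choose coordinates in which $\pi$ is a coordinate projection. Consider the set
of $x$ such that
\[
\mu_{[x]_\pi}(\cD_n(x))<n^{-2}\,\frac{\mu(\cD_n(x))}{\pi\mu(\cD_n(\pi x))}.
\]
Integrating over fibers shows that it meets each $D\in\cD_n$ in measure at most
$n^{-2}\mu(D)$. By Borel--Cantelli, a.e.\ $x$ belongs to it for only finitely many
$n$. Since $\mu$ and $\pi\mu$ are exact dimensional, of dimensions $\dim P$ and
$E_P(\pi)$, (1) follows.

(2) Let $W\in\cW$ attain the minimum in \eqref{eq:min}, and put $V=W+K$. By
\eqref{eq:trivial}, $e(V)\le e(W)$, so $e(K)\ge e(V)+\dim V-\dim K$. The
hypothesis forces $V=K$. Thus $W\subseteq K$ and $e(W)=e(K)$. Almost every
conditional measure on a translate of $K$ is then an average of conditional
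measures on translates of $W$, and these have dimension $\dim P-e(K)$. So it
vanishes on all Borel sets of smaller Hausdorff dimension, and its lower local
dimension is a.e.\ at least $\dim P-e(K)$. With (1) this proves
\eqref{eq:conservation}.

Finally, if $\dim P\le1$ then either $E_P(\pi)<1$ and (2) applies, or
$E_P(\pi)=\dim P$ and (1) suffices.
\end{proof}

\subsection{Invariance under groups of linear maps}\label{sub:groups}

\begin{proof}[Proof of Corollary \ref{cor:group}]
Since $e(K)$ is an almost sure value, the hypothesis gives $e(aK)=e(K)$ for
$a\in A$. Lower semi-continuity gives $e(aK)\le e(K)$ for $a$ in the closure of
$A$, and applying this to $a^{-1}$ gives equality. Hence the closure of $A$
preserves $\cW$. The $A^\circ$-orbit of an essential subspace is connected and
countable, so it is a point. If $A^\circ$ is irreducible then
$\cW\subseteq\{\{0\},\R^d\}$, and the last claim follows from \eqref{eq:trivial}
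and \eqref{eq:min}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:selfsimilar}]
After scaling, $\nu$ is supported in the unit ball. We construct a cascade. In the
first stage choose $g\in G$ according to Haar measure and put $\mu=g\nu$. In the
second choose $i_1,i_2,\dots$ independently with law $(p_i)$, and put
$Z=g\lim_n\varphi_{i_1}\cdots\varphi_{i_n}(0)$. Let $\cF_t$ be the partition
according to the shortest initial word $i_1\dots i_n$ with
$r_{i_1}\cdots r_{i_n}\le2^{-t}$, and let $\mu_t=gU_{i_1}\cdots U_{i_n}\nu$. Then
(C1) holds, and $\mu_t$ is distributed like $\mu$ by invariance of Haar measure.

We use two results of Falconer and Jin \cite[Section 2 and Theorem 3.1(ii)]{FJ}.
First, the skew product $((i_n),g)\mapsto((i_{n+1}),gU_{i_1})$ is ergodic. Second,
for each $K$ and a.e.\ $g$ the measure $\pi_Kg\nu$ is exact dimensional, with
dimension independent of $g$. These are stated for orientation-preserving maps; in
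general, replace $U_i$ by $U_i\oplus\det U_i$ on $\R^{d+1}$. The second result is
(C3). The first gives the limit in (C2), by the ergodic theorem applied to
$\phi(gU_{i_1}\nu)\log(1/r_{i_1})$ and to $\log(1/r_{i_1})$.

By invariance of Haar measure, $e$ is $G$-invariant. As in the previous proof, all
essential subspaces are $G^\circ$-invariant. Fix one $g$ such that $g\nu$
satisfies \eqref{eq:cascademain} for all smooth maps, and apply this to
$f\circ g^{-1}$. We get
\[
D_{f\nu}(f(x))=e(g\ker Df(x))=e(\ker Df(x))\qquad\text{for $\nu$-a.e.\ }x.
\]
In particular every $\pi\nu$ is exact dimensional of dimension $e(\ker\pi)$, which
is constant on $G$-orbits. The formula in the theorem now follows from
\eqref{eq:trivial} and \eqref{eq:min}. For the last assertions, note that
$e(W)+\dim W\ge\dim\nu$ by \eqref{eq:trivial}, so
$e(W)+\min\{k,\dim W\}\ge\min\{k,\dim\nu\}$.
\end{proof}

\section{Constructions}

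\subsection{Maps of finite smoothness}\label{sub:Cq}

This example is a variation on \cite[Section 8.1]{H}. Let $\nu$ be the law of
$\sum_{n\ge1}\xi_n4^{-n}$, where the $\xi_n$ are independent and uniform in
$\{0,1\}$, and let $\mu=\nu\times\nu$. The measure $\mu$ is fixed by base-$4$
magnification, so it defines an ergodic CP-distribution. The centering $P$ has
dimension $1$, and its typical measures have restrictions that are homothetic
copies of $\mu$, up to a scalar.

Fix $q\ge1$ and define $g$ on $\supp\nu$ by
$g(\sum\xi_n4^{-n})=\sum\xi_n4^{-(q+1)n}$. Then
$|g(y)-g(y')|=O(|y-y'|^{q+1})$. By Whitney's extension theorem, $g$ extends to a
$C^q$ function with $g'=0$ on $\supp\nu$. For $f(x,y)=x+g(y)$ we thus have
$E_P(Df)=\dim\nu=1/2$ on $\supp\mu$. However, the base-$4$ digits of $f(x,y)$ are
independent. They have entropy $3/2$ at positions divisible by $q+1$ and entropy
$1$ elsewhere. Therefore
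\[
\dim f\mu=\frac12+\frac1{4(q+1)},
\]
and Theorem \ref{thm:main} fails for $C^q$ maps.

The same computation shows that for each $j\ge0$ the image of $\mu$ under
$(x,y)\mapsto x+4^{-j}y$ has dimension $3/4$. The kernels of these maps are
therefore essential, so $\cW$ is infinite.

\subsection{Conditional measures that are not exact dimensional}\label{sub:counter}

We prove Proposition \ref{prop:counter}. Let $\omega_n,\xi_n,\zeta_n$, $n\ge1$, be
independent random elements of $\{0,1\}$, where $\xi_n,\zeta_n$ are uniform and
$\omega_n=1$ with probability $\alpha/2$. Let $\mu_\omega$ be the law, given
$\omega$, of
\[
(X,Y)=\Big(\sum\omega_n\xi_n2^{-n},\ \sum\omega_n\zeta_n2^{-n}\Big).
\]
The pair $(\mu_\omega,(X,Y))$ defines a dyadic CP-distribution of dimension
$\alpha$. It is ergodic, being a factor of a Bernoulli shift. Let $P$ be its
centering. All components of $\mu_\omega$ at a given level coincide. So, up to a
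homothety and a scalar, a $P$-typical measure is a sum of translates of a typical
$\mu_\omega$ carried by disjoint unit squares. It therefore suffices to find $\pi$
for a typical $\mu_\omega$.

Fix a typical $\omega$. It contains every finite word infinitely often. Put
$a_0=0$. Given $a_{j-1}$, let $n_j=(j+1)(a_{j-1}+1)$ and choose $a_j\ge n_j+j$
such that, with $L_j=a_j+(j+1)n_j$,
\[
\omega_t=1\quad\text{for }a_j-j<t\le a_j+n_j,\qquad
\omega_t=0\quad\text{for }a_j+n_j<t\le L_j.
\]
Note that $a_{j+1}-(j+1)\ge n_{j+1}\ge L_j$. Define
\[
\beta=\sum_{i\ge0}2^{-a_i},\qquad\beta_j=\sum_{i<j}2^{-a_i},\qquad
\pi(x,y)=x+\beta y.
\]
The runs of zeros will make $\pi(x,y)$ reveal long blocks of digits of $y$. The
runs of ones will prevent it from revealing too much about the earlier digits.

\begin{lem}
Every fiber of $\pi$ meets $\supp\mu_\omega$ in a set of Hausdorff dimension zero.
\end{lem}

\begin{proof}
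Let $(x,y)\in\supp\mu_\omega$ and $x+\beta y=z$. Both $x$ and $y$ are within
$2^{-L_j}$ of $2^{-a_j-n_j}\Z$. Hence $x+\beta_jy$ is within $O(2^{-L_j})$ of
$2^{-a_j-n_j-a_{j-1}}\Z$. Also $\beta=\beta_j+2^{-a_j}+O(2^{-L_j})$. It follows
that $y$ is within $O(2^{-(j+1)n_j})$ of $2^{a_j}z+2^{-n_j-a_{j-1}}\Z$. Since
$a_{j-1}\le n_j$, for every $j$ the intersection is covered by $O(4^{n_j})$
segments of length $O(2^{-(j+1)n_j})$.
\end{proof}

\begin{lem}
With $\omega$ fixed,
$\liminf_j\frac1{n_j}H\big(Y_{n_j}\mid\pi(X,Y)\big)\ge\alpha-1$.
\end{lem}

\begin{proof}
Let $n=n_j$. Write $X=X'+X''$ and $Y=Y'+Y''$, where $X',Y'$ are the sums of the
first $n$ terms. Thus $Y'$ carries the same information as $Y_n$. We have
\[
\pi(X,Y)=S+\beta Y''+R,\qquad S=X'+\beta_jY',\qquad R=X''+\sum_{i\ge j}2^{-a_i}Y'.
\]
For $i\ge j$, the terms of $X''$ with $a_i-i<t\le a_i+n_i$ add up to a uniform
element of $2^{-a_i-n_i}\Z\cap[0,2^{i-a_i})$. These blocks of terms are disjoint,
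hence independent. The number $2^{-a_i}Y'$ belongs to the same lattice and lies in
$[0,2^{-a_i})$. Adding it to the $i$-th block therefore changes the law of that
block by at most $2^{-i}$ in total variation.

It follows that, given $(X',Y',Y'')$, the law of $R$ is within $2^{1-j}$ of the
law of $X''$. On an enlarged probability space there is thus a variable
$\tilde R$, independent of $(X',Y',Y'')$, which equals $R$ outside an event of
probability at most $2^{1-j}$. Conditioning on the indicator of that event, and
using that $Y'$ takes at most $2^n$ values,
\[
H(Y'\mid\pi(X,Y))\ge H(Y'\mid S,Y'',R)\ge H(Y'\mid S,Y'',\tilde R)-1-2^{1-j}n.
\]
By independence, the last entropy equals $H(Y'\mid S)=H(X',Y')-H(S)$. Now
$H(X',Y')=2\sum_{t\le n}\omega_t=\alpha n+o(n)$. The variable $S$ takes at most
$3\cdot2^{n+a_{j-1}}$ values, and $a_{j-1}=o(n)$. The lemma follows.
\end{proof}

Write $\mu=\mu_\omega$. By the first lemma, $\underline D_{\mu_{[x]_\pi}}(x)=0$
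for $\mu$-a.e.\ $x$. Theorem \ref{thm:fibers}(2) then rules out $E_P(\pi)<1$. So
$E_P(\pi)=1$, and Theorem \ref{thm:fibers}(1) gives
$\overline D_{\mu_{[x]_\pi}}(x)\le\alpha-1$ a.e. On the other hand, $y$ is a
bi-Lipschitz coordinate on each fiber, so the second lemma, Fatou's lemma and
\eqref{eq:fatou} give
\[
\int\overline D_{\mu_{[x]_\pi}}(x)\,d\mu(x)\ge\alpha-1.
\]
Hence $\overline D_{\mu_{[x]_\pi}}(x)=\alpha-1$ a.e., which completes the proof of
Proposition \ref{prop:counter}.

\end{document}
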